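\documentclass{article}

\usepackage{amsthm,amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Fr}{\mathrm{Fr}}

\theoremstyle{plain}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[theorem]
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{note}{Note}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Non-Splitting at Infinitely Many Primes for Galois Representations Associated to Almost All Elliptic Curves \mbox{(mod $p$)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
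\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ with newform $f=\sum a_nq^n$, and let $p\geq5$ be a prime of good reduction.
Write $\rho_{E,p}$ for the action on $E[p]$ of a decomposition group at $p$.
At a supersingular prime this action is always tamely ramified.
At an ordinary prime we have
$$\rho_{E,p}=\left(\begin{matrix}\chi\psi^{-1}&\ast\\0&\psi\end{matrix}\right),$$
with $\chi$ the cyclotomic character and $\psi$ unramified, and the ramification is wild exactly when this extension does not split.

Serre conjectured, and Gross \cite{Gr} proved, that the extension splits if and only if $f$ has a companion form modulo $p$.
Coleman and Voloch \cite{CV} gave another proof of Serre's criterion in weights $2<k\leq p$.
McMurdy \cite{Mc} found a splitting criterion for certain forms in the exceptional case, where being split is stronger than being tame.
In this work the splitting is measured by a Serre-Tate invariant $q_p$, and the criteria decide whether $q_p$ is trivial for one given prime.
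They do not tell us what happens as the prime varies.
For a curve without complex multiplication one expects $q_p$ to be trivial with probability $1/p$, but even the following is open.

\begin{question}
Suppose $E$ does not have complex multiplication. Is $\rho_{E,p}$ wildly ramified for infinitely many $p$?
Equivalently, are there infinitely many ordinary primes at which $f$ has no companion form?
\end{question}

As far as we know, it has not been shown that even one such curve exists.
The $p$-adic representation is known not to split, by Serre-Tate theory \cite{Se}, and this has been extended to Hida families \cite{GV} and to other forms of weight two \cite{Zh}.
However, those results put no condition on $q_p$.
David and Weston \cite{DW} counted companion primes with $a_p=\pm1$ on average over a box of curves.
Their box must be large compared with the primes, so only finitely many primes are ever considered with a given box.

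The Question is an elliptic analogue of asking for infinitely many $p$ with $2^{p-1}\not\equiv1\pmod{p^2}$, which is the condition for the Kummer class of $2$ to be wildly ramified at $p$.
That problem was solved only in 2026, by Bachmann \cite{Ba}, adapting a method of Matsusaka (see also \cite{NW}).

We will answer the Question affirmatively for $100\%$ of elliptic curves.
More precisely, consider the curves $y^2=x^3+ax+b$ with $|a|\leq X^2$ and $|b|\leq X^3$.
{\em For all but a proportion $O(X^{-1/41})$ of these curves, the primes at which $\rho_{E,p}$ is wildly ramified have upper density at least $1-X^{-1/41}$.}
This is a special case of the Main Theorem (Theorem \ref{main}), which applies to any smooth projective family over an open subset of affine space and to any closed condition on the analogue of $q_p$.
It gives the corresponding statement for hyperelliptic curves of every genus, and for hypersurfaces of degree at least $3$ other than cubic surfaces.
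Over cyclotomic fields the method also produces individual examples, such as $y^2=(x-2)(x-3)(x-\zeta_N)$ for every large odd $N$.

From Matsusaka and Bachmann we take the idea of building a nonzero determinant whose matrix loses rank modulo every bad prime in a long interval.
Our matrix is made from Taylor coefficients of solutions of the Gauss-Manin equation.
In Sections 2 and 3 we define $q_p$ by means of the divided Frobenius, and show that this operator has degree $O(p)$ in the parameters of the family.
The invariant $q_p$ also depends on the Fermat quotients of the parameters, as in Buium's theory \cite{Bu}, and about these we know nothing.
The key step, in Section 4, is to eliminate the Fermat quotient between two translates of the family.
This leaves a single relation of degree $O(p)$, which the Gauss-Manin solutions satisfy to order $p$ wherever both translates are bad.
Section 5 shows that two such relations make the determinant too divisible, and in Section 6 we average over the translates.

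\section{$\rho_\xi$ and the Divided Frobenius $\Phi$}

We begin with a smooth projective family $\cX$, with geometrically connected fibres, over a nonempty open subset of $\mathbb{A}^n_\Q$.
Let $H$ be its primitive de Rham cohomology in a fixed degree $w\geq1$.
It carries the Hodge filtration, the Gauss-Manin connection $\nabla$ and a polarization form.

After shrinking the base we may assume that everything is defined over
$$S=\mathrm{Spec}\,A,\qquad A=\Z[x_1,\dots,x_n,1/\Delta],$$
where $\Delta$ is nonconstant.
We also assume that all Hodge and de Rham cohomology modules are free and commute with base change, that the Lefschetz decomposition holds over $A$, and that the form on $H$ is perfect.
We fix a basis of $H$ adapted to the filtration.
We will shrink $S$ a few more times, and in particular we take $\Delta$ to be divisible by all small primes.
From now on $p$ is a prime not dividing $\Delta$ in $\Z[x]$.

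Let $W$ be the Witt vectors of $\overline{\mathbb{F}}_p$, with Frobenius $\sigma$.
For $\xi\in S(W)$ let $\rho_\xi$ be the representation of the inertia group, $Gal(\overline{W[1/p]}/W[1/p])$, on the primitive part of the \'etale cohomology $H^w(\overline{\cX}_\xi,\Fp)$.
We write $\Fr$ for the absolute Frobenius in characteristic $p$.
The next theorem collects the facts which we need from \cite{Ma}, \cite{FL}, \cite{FM} and \cite{Fa}.

\begin{theorem}\label{cris}
Let $B$ be an $A$-algebra which is either $W$ or the $p$-adic completion of a smooth $\Z_p$-algebra, and let $\varphi$ be a lifting of Frobenius to $B$.\\
1. The crystalline Frobenius $F_\varphi:\varphi^*H_B\rightarrow H_B$ is horizontal and multiplies the polarization form by $p^w$.\\
2. $F_\varphi$ is divisible by $p^i$ on $\varphi^*\Fil^i$, and the maps $p^{-i}F_\varphi$ induce an isomorphism $\Phi_\varphi:\Fr^*\gr H\rightarrow H$ over $B/p$.\\
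3. If $B=W$ and $A\rightarrow W$ is the point $\xi$, then $(H_\xi/p,\Fil,\Phi_\sigma)$ is the Fontaine-Laffaille module of $\rho_\xi$. The Fontaine-Laffaille functor is exact and fully faithful in degrees $0,\dots,w$, and modules concentrated in degree $i$ correspond to sums of copies of $\chi^{-i}$.
\end{theorem}

In the situation of part 3 we will write $\Phi_\xi$ for $\Phi_\sigma$.
By parts 1 and 2, $p^wF_\varphi^{-1}$ is integral and $\Phi_\varphi$ is an isometry for the form which pairs $\gr^i$ with $\gr^{w-i}$.

Let $F$ and $\Phi$ be the operators attached to the lifting $x_j\mapsto x_j^p$ on the completion of $A$.
Put $\nabla_j=\nabla(\partial/\partial x_j)$, and let $\theta_j$ be the Frobenius pullback of the Kodaira-Spencer map $\gr\nabla_j$.
The $\theta_j$ commute and lower degrees by one.
If we divide the horizontality of $F$, and Taylor's formula for a change of lifting, by $p^i$ on $\Fil^i$, we obtain
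\begin{align}
\nabla_j\circ\Phi&=\Phi\circ(\partial_j+x_j^{p-1}\theta_j),\label{hor}\\
\Phi_\varphi&=\Phi\circ\exp\Big(\sum_j\frac{\varphi(x_j)-x_j^p}{p}\,\theta_j\Big).\label{taylor}
\end{align}
Here $\partial_j$ differentiates coordinates in the pulled back basis of $\Fr^*\gr H$.

We need two estimates which are uniform in $p$.
Say that a function on $S_\Q$ or $S_{\Fp}$ has {\em size} at most $b$ if its product with $\Delta^b$ is a polynomial of degree at most $b(1+\deg\Delta)$.

\begin{theorem}\label{size}
The entries of $\Phi$ and $\Phi^{-1}$ have size $O(p)$.
\end{theorem}
\begin{proof}
Since $\Phi$ is an isometry it is enough to treat $\Phi$.
We must bound its poles along the complement of $S$ in $\PP^n$.

Let $\mathcal{D}$ be a component of this complement over $\Q$.
Apply the semistable reduction theorem \cite{KKMS} at the generic point of $\mathcal{D}$ and spread out.
After inverting finitely many primes we get a smooth affine scheme $\mathrm{Spec}\,A'$ with \'etale coordinates $y_1,\dots,y_n$, and a generically finite map to $\PP^n$.
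This map sends $y_1\neq0$ into $S$ and $y_1=0$ dominantly to $\mathcal{D}$.
The family extends to a projective semistable family over $A'$, and we may assume that its logarithmic de Rham cohomology is free.
Let $H'$ be the part of degree $w$.

Take $\varphi(y_j)=y_j^p$.
Logarithmic de Rham cohomology computes logarithmic crystalline cohomology \cite[Thm. 6.4]{Ka}, so Frobenius gives a map $\varphi^*H'\rightarrow H'$ over the completion $\widehat{A'}$ which is compatible with $F_\varphi$.
The inclusion of $H$ in $H'[1/y_1]$ and the projection onto $H$ have poles of order independent of $p$, and $\varphi$ multiplies such orders by $p$.
So the entries of $F_\varphi$ lie in $y_1^{-Cp}\widehat{A'}$ for a constant $C$.
As $y_1$ is not a zero divisor modulo $p$, dividing by $p^i$ does not change this, and $\Phi_\varphi$ has a pole of order at most $Cp$.

The $\theta_j$ and the functions $(\varphi(x_j)-x_j^p)/p$ also have poles of order $O(p)$.
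By (\ref{taylor}) the same holds for the pullback of $\Phi$.
For large $p$ every component of the reduction of $\mathcal{D}$ is dominated by a component of $y_1=0$, and pulling back cannot decrease the order of a pole.
\end{proof}

The second estimate is the familiar fact that Gauss-Manin solutions are $G$-functions (see \cite{An}, \cite{DR}).
We include Dwork's short argument in order to have it uniformly in the base point.
Let $U(x,h)=\sum_\alpha G_\alpha(x)h^\alpha$ be the matrix of horizontal sections at $x+h$ with $U(x,0)=1$, and put $\Lambda_T=\mathrm{lcm}(1,\dots,T)$.

\begin{theorem}\label{denom}
The matrix $\alpha!\,G_\alpha$ has entries in $A$.
There is an integer $C$ such that the entries of $\Delta^{C|\alpha|}G_\alpha$ are polynomials of degree $O(|\alpha|)$, whose coefficients have absolute value $e^{O(|\alpha|)}$ and denominator dividing $\Lambda_{|\alpha|}^{2w}$.
\end{theorem}
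\begin{proof}
Write the equations for a horizontal section as $\partial_jU=M_jU$.
Raising $\alpha_j$ by one replaces $\alpha!\,G_\alpha$ by $\partial_j(\alpha!\,G_\alpha)+\alpha!\,G_\alpha M_j$.
By induction this gives every assertion except the one on denominators.
Since $v_p(\alpha!)\leq|\alpha|$, it also disposes of the primes dividing $\Delta$, and of the primes greater than $|\alpha|$.

For any other $p$ let $\xi\in S(W)$ have Teichm\"uller coordinates.
As $F$ is horizontal,
$$U(\xi,h)=F(\xi+h)\,U\big(\xi^p,(\xi+h)^p-\xi^p\big)\,F(\xi)^{-1}.$$
On the polydisc $|h|\leq1/p$ we have $|U|\leq1$.
Since $|F(\xi)^{-1}|\leq p^w$, induction gives $|U|\leq p^{wk}$ on $|h|\leq p^{-1/p^k}$.
Taking $k=\lfloor\log_p|\alpha|\rfloor+1$ we find $|G_\alpha(\xi)|<p^{wk+1}$, and hence $|G_\alpha(\xi)|\leq p^{2w\lfloor\log_p|\alpha|\rfloor}$.
The reductions of the points $\xi$ are Zariski dense, so the coefficients satisfy the same bound.
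\end{proof}

\section{The Splitting Invariant $q_p$ and the Variety $Y$}

\begin{definition}
For $\xi\in S(W)$ the {\em splitting invariant} is the flag $q_p(\xi)=\Phi_\xi^{-1}(\Fil)$ in $\Fr^*\gr(H_\xi/p)$.
We call it {\em trivial} if $q_p^i=\bigoplus_{j\geq i}\gr^j$ for every $i$.
\end{definition}

We will say that $\xi$ is ordinary when the Newton and Hodge polygons of $H_\xi$ agree.

\begin{theorem}\label{split}
1. The point $\xi$ is ordinary iff $q_p^i\cap\bigoplus_{j<i}\gr^j=0$ for every $i$.\\
2. If $\xi$ is ordinary, then $\rho_\xi$ is tame iff it is a sum of powers of $\chi$, and this holds iff $q_p(\xi)$ is trivial.\\
3. If $w=1$ and $q_p^1\cap\gr^1=0$, then $\mathrm{Pic}^0(\cX_\xi)$ has no point of order $p$ over $W[1/p]$.
\end{theorem}
\begin{proof}
The matrix of Frobenius is a lifting of $\Phi_\xi$ times a diagonal matrix of powers of $p$.
Taking exterior powers, we see that the Newton polygon passes through a vertex of the Hodge polygon iff the corresponding leading minor of $\Phi_\xi$ is nonzero.
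This is part 1.

In that case the subspaces $\Phi_\xi(\bigoplus_{j\leq i}\gr^j)$ are Fontaine-Laffaille submodules, and each successive quotient is concentrated in one degree.
So $\rho_\xi$ is an iterated extension of powers of $\chi$.
It is tame iff its image has order prime to $p$, and this holds iff it is the sum of these characters.
By Theorem \ref{cris} this means that the module is a sum of modules concentrated in single degrees.
That in turn says $\Phi_\xi(\gr^i)\subset\Fil^i$ for all $i$, which gives part 2.

Finally, a point of order $p$ gives a copy of $\chi^{-1}$ in $\rho_\xi$.
This gives a submodule concentrated in degree $1$, which lies in $\Fil^1\cap\Phi_\xi(\gr^1)$.
\end{proof}

\begin{note}
For an ordinary elliptic curve, $q_p^1$ is the graph of a map $\gr^1\rightarrow\gr^0$.
By part 2 this map vanishes exactly when the extension class called $q_p$ in \cite{Gr} and \cite{Mc} is trivial.
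\end{note}

Next we describe the variety in which the Hodge flag moves.
Let
$$V=\bigotimes_{i=1}^w\ \bigwedge\nolimits^{\mathrm{rank}\,\Fil^i}H,$$
and let $V_0$ be the result of applying the same tensor operations to $\gr H$.
Flags of the Hodge type are identified with lines in $V$ or $V_0$ by the Pl\"ucker embedding.
Let $\ell$ be a basis of the line in $V$ which corresponds to $\Fil$.

Let $I\subset\mathrm{Sym}_A(V^\vee)$ be the graded ideal of forms which vanish on $\ell$ together with all of their covariant derivatives.
Put
$$\cR=\bigoplus_L\cR_L=\mathrm{Sym}_A(V^\vee)/I,\qquad Y=\mathrm{Proj}\,\cR.$$
Each $\cR_L$ inherits a connection.
Near a complex point $x$ we may trivialize $V$ by horizontal sections, and then $\ell$ becomes the period map.
The fibre of $I$ at $x$ is the ideal of the image of a small ball under this map, so it is prime.
After shrinking $S$ we may therefore assume that every $\cR_L$ is free, and that every geometric fibre of $\cR$ is a domain.
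We fix a basis of each $\cR_L$.

Let $d$ be the dimension of the fibres of $Y$.
{\em We assume from now on that the period map is not constant}, which means $d\geq1$.
For large $L$ the rank $R_L$ of $\cR_L$ is a polynomial in $L$ of degree $d$.
Let $\Gamma$ be the monodromy group of $H$ on $S(\C)$.

\begin{theorem}\label{irred}
For every $L$, the monodromy representation of $\Gamma$ on $\cR_L\otimes\C$ is irreducible.
\end{theorem}
\begin{proof}
The dual of $\cR_L\otimes\C$ is the smallest flat subbundle of $V^{\otimes L}$ containing $\ell^{\otimes L}$.
This line is the last nonzero step of the Hodge filtration.
By a theorem of Deligne \cite[Prop. 1.13]{De}, $V^{\otimes L}$ decomposes as a complex variation of Hodge structure into a sum $\bigoplus S_i\otimes T_i$, with $S_i$ irreducible as a local system and $T_i$ constant.
A last step of rank one must lie in a single summand, and there in the product of $S_i$ with a line of $T_i$.
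\end{proof}

\begin{definition}
Let $Z$ be a closed subscheme of the bundle of lines in $V_0$, and let $Z_\xi$ be the fibre of $\Fr^*Z$ at the reduction of $\xi$.
We say that $\xi\in S(W)$ is {\em special} (for $Z$, at $p$) if $q_p(\xi)\in Z_\xi$ but $\Phi_\xi^{-1}(Y_\xi)\not\subset Z_\xi$.
\end{definition}

For example, let $Z$ consist of the trivial flag.
As $d\geq1$ the second condition is automatic, so special means ordinary and tame.

For a second example, say that the family has {\em full monodromy} if $\Gamma$ is Zariski dense in the isometry group of the polarization form.
By Witt's theorem $Y_x$ is then the whole variety of self-dual flags, and after shrinking $S$ this holds at every geometric point.
Since $\Phi_\xi$ is an isometry, $\Phi_\xi^{-1}(Y_\xi)$ is the variety of self-dual flags in $\Fr^*\gr H$, and it is irreducible of positive dimension.
Let $Z_{\mathrm{bad}}$ be the union of three closed sets: the flags which fail the condition in part 1 of Theorem \ref{split}, the trivial flag, and (if $w=1$) the flags with $q^1\cap\gr^1\neq0$.
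None of the three contains every self-dual flag.
Hence a point which is not special for $Z_{\mathrm{bad}}$ is ordinary, has $\rho_\xi$ wildly ramified, and (if $w=1$) satisfies the conclusion of part 3.

\section{Computing $q_p$ Along a Curve}

In this section and the next, $Z$ is defined by a single form $z$ on $V_0$.
By a {\em curve} we will mean a map $g=(g^1,\dots,g^n)\in\Z[t]^n$, of degree at most a fixed number $e$, with $\Delta(g(t))\neq0$.
We fix four curves $g_1,\dots,g_4$ and put $\Delta_g=\prod_i\Delta(g_i(t))$.
We take $p$ to be large in terms of these curves.

It will be important that constants written $C$ depend only on the family, on $z$ and on $e$, and later on an exponent $\kappa$.
They do not depend on the curves.
Their values may change from line to line.

Let $g$ be one of the four curves and let $\lambda$ be a new variable.
Formula (\ref{taylor}) suggests attaching to the ``lifting'' $t\mapsto t^p+p\lambda$ the operator
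$$\Phi_g(t,\lambda)=\Phi(g(t))\circ\exp\Big(\sum_j\frac{g^j(t^p)-g^j(t)^p}{p}\,\theta_j+\lambda\Theta\Big),\qquad\Theta=\sum_j\Big(\frac{dg^j}{dt}\Big)^p\theta_j.$$
This is an isomorphism over $\Fp[t,1/\Delta_g,\lambda]$.
Both it and its inverse have degree at most $w$ in $\lambda$.
The entries of $\theta_j$ and $\Theta$ are $p$th powers.
So when we differentiate using (\ref{hor}), the terms $(g^j)^{p-1}(dg^j/dt)\theta_j$ cancel, and we are left with
\begin{equation}\label{flat}
\nabla_t\circ\Phi_g=\Phi_g\circ(\partial_t+t^{p-1}\Theta),\qquad\partial_\lambda\circ\Phi_g=\Phi_g\circ(\partial_\lambda+\Theta).
\end{equation}
We use the same name for the induced isomorphism $\Fr^*V_0\rightarrow V$.

If $u$ is a point in characteristic $0$ with $\Delta_g(u)\neq0$, let $v_{g,u}$ be the horizontal section of $g^*V$, as a power series in $t-u$, whose value at $u$ is $\ell$.
When $u\in W$ and $\Delta_g(u)$ is a unit, its terms of order less than $p$ are integral by Theorem \ref{denom}.
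For the rest of this section $u$ is a point of this kind.

\begin{theorem}\label{const}
Let $\lambda_u(t)=(\sigma(u)+(t-u)^p-t^p)/p\in W[t]$.
Modulo $(p,(t-u)^p)$, the vector $\Phi_g(t,\lambda_u(t))^{-1}v_{g,u}$ is constant and spans the line of $q_p(g(u))$.
\end{theorem}
\begin{proof}
We have $\lambda_u'=(t-u)^{p-1}-t^{p-1}$.
By (\ref{flat}), the operator $\Phi_g(t,\lambda_u(t))$ carries $\partial_t+(t-u)^{p-1}\Theta$ to $\nabla_t$.
So the derivative of our vector vanishes modulo $(t-u)^{p-1}$, and the vector is constant modulo $(t-u)^p$.

To find the constant, note that $\sigma(g(u))=g(u^p+p\lambda_u(u))$.
Hence $\Phi_g(u,\lambda_u(u))=\Phi_{g(u)}$ by (\ref{taylor}).
\end{proof}

The polynomial $\lambda_u$ contains the unknown Fermat quotient of $u$.
However, it is the same for every curve $g$, so we can eliminate it between two of them.
Write $\cR^{(i)}$ for the pullback of $\cR$ by $g_i$, and $v_{i,u}$ for $v_{g_i,u}$.
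Forms in $I$ vanish identically on $v_{i,u}$, so elements of $\cR^{(i)}$ can be evaluated there.

\begin{theorem}\label{elim}
Suppose there is a point $u$ such that $g_1(u)$ and $g_2(u)$ are both special.
Then there are $k_1,k_2\leq C$ and a nonzero element $\Psi$ of $\cR^{(1)}_{k_1}\otimes\cR^{(2)}_{k_2}$ over $\Fp[t,1/\Delta_g]$, whose coordinates are polynomials of degree at most $Cp$, such that
$$\Psi(v_{1,u},v_{2,u})\equiv0\pmod{(p,(t-u)^p)}$$
for every such point $u$.
\end{theorem}
\begin{proof}
For $i=1,2$ let $s_i\in\cR^{(i)}_{\deg z}[\lambda]$ be the image of the form $(\Fr^*z)\circ\Phi_{g_i}(t,\lambda)^{-1}$.
Its degree in $\lambda$ is at most $C$.
By Theorem \ref{size}, multiplication by a power of $\Delta_g$ turns its coordinates into polynomials of degree at most $Cp$ in $t$.

Suppose $g_i(u)$ is special.
The second condition in the definition says that $s_i$ is nonzero at $(t,\lambda)=(u,\lambda_u(u))$, so $s_i\neq0$.
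The coefficients of $\Fr^*z$ are constant modulo $(t-u)^p$.
So the first condition and Theorem \ref{const} give
\begin{equation}\label{van}
s_i(\lambda_u(t))(v_{i,u})\equiv0\pmod{(p,(t-u)^p)}.
\end{equation}

If one of the $s_i$ does not involve $\lambda$, we take it for $\Psi$.
Otherwise we take the resultant of $s_1$ and $s_2$ with respect to $\lambda$.
In either case we clear denominators by a power of $\Delta_g$.
The resultant is bihomogeneous and lies in the ideal $(s_1,s_2)$, so the bounds are clear and the congruence follows from (\ref{van}).
It remains to prove that the resultant is not zero.

Let $K=\Fp(t)$ and $B_i=\cR^{(i)}\otimes K$.
These algebras are geometrically integral, so $B_1\otimes_KB_2$ is a domain.
If the resultant vanishes, $s_1$ and $s_2$ have a common root $\alpha$ in an algebraic closure of its fraction field.
Then $\alpha$ is algebraic over both $B_1$ and $B_2$.
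These are algebraically independent over $K$, so $\alpha$ is algebraic over $K$.

Now $B_1$ and $K(\alpha)$ are linearly disjoint, so $\alpha$ is a root of every coordinate of $s_1$.
The ideal of $K[\lambda]$ generated by these coordinates therefore has a monic generator $\lambda^k+c\lambda^{k-1}+\cdots$ with $1\leq k\leq C<p$.

By (\ref{flat}), $s_1$ is killed by $\nabla_t-t^{p-1}\partial_\lambda$.
So this ideal is stable under the derivation $\partial_t-t^{p-1}\partial_\lambda$.
The derivation lowers the degree of a monic polynomial, and hence must kill the generator.
This gives $dc/dt=kt^{p-1}$.
But the derivative of a Laurent series in characteristic $p$ has no term in $t^{p-1}$, and we have a contradiction.
\end{proof}

\section{Estimates for a Determinant}

We will call the curves $g_1,\dots,g_4$ {\em independent} if the monodromy group of $\bigoplus g_i^*H$ on the set $\Delta_g\neq0$ in $\C$ is all of $\Gamma^4$.

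Let $\Xi$ be a Galois-stable set of $m$ algebraic integers at which $\Delta_g$ does not vanish.
For large $p$ we may regard $\Xi$ as a subset of $W$, and this subset does not depend on the embedding.
Its points are distinct modulo $p$, and $\Delta_g$ is a unit at each of them.
Let $\mu_p$ be the proportion of $u\in\Xi$ for which all four points $g_i(u)$ are special at $p$.
For the remaining primes put $\mu_p=0$.

\begin{theorem}\label{det}
Suppose that the curves are independent and that $m\geq2$.
Suppose also that the coefficients of the $g_i$ and the elements of $\Xi\subset\C$ have absolute value at most $m^\kappa$.
Then
$$\limsup_{P\rightarrow\infty}\frac1{\pi(P)}\sum_{p\leq P}\mu_p\ \leq\ C\,m^{-1/(8d+2)}\log m.$$
\end{theorem}
\begin{proof}
We may assume that $m$ is large. Put
$$L=\lfloor m^{1/(4d+1)}\rfloor,\qquad\cE=\cR_L^{(1)}\otimes\cR_L^{(2)}\otimes\cR_L^{(3)}\otimes\cR_L^{(4)}.$$
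The rank of $\cE$ is $R=R_L^4$, and $RL\leq Cm$.
Let $D$ be an integer which will tend to infinity.
The symbol $O_*$ will allow dependence on everything except $D$ and $p$.

For a section $\eta$ of $\cE$ and $u\in\Xi$, let $\eta(v_u)$ be the power series in $t-u$ obtained by evaluating $\eta$ on $v_{1,u},\dots,v_{4,u}$.
For an integer $T$ we form a matrix $\mathcal{M}$ with $RD$ rows and $mT$ columns.
The rows are indexed by the sections $t^k\eta$, with $\eta$ in the basis of $\cE$ and $0\leq k<D$.
The columns are indexed by the pairs $(u,j)$, with $u\in\Xi$ and $0\leq j<T$.
The entry is the coefficient of $(t-u)^j$ in $t^k\eta(v_u)$.

Our first lemma is a zero estimate of Shidlovsky's type (compare \cite{BB}).

\begin{lemma}\label{zero}
One can choose $T$ with $mT=RD+O_*(1)$ so that $\mathcal{M}$ has rank $RD$.
\end{lemma}
\begin{proof}[Proof (of lemma)]
By Theorem \ref{irred} and independence, $\cE$ has irreducible monodromy.
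Let $\eta\neq0$ be a section whose coordinates are complex polynomials of degree less than $D$.
Then $\eta,\nabla_t\eta,\dots,\nabla_t^{R-1}\eta$ are linearly independent over $\C(t)$, as otherwise they would span a proper subconnection.
Their determinant, multiplied by a fixed power of $\Delta_g$, is thus a nonzero polynomial of degree at most $RD+c$, where $c=O_*(1)$.

Suppose that $\eta(v_u)$ vanishes to order $T$ at every $u\in\Xi$.
Its derivatives are the series $(\nabla_t^j\eta)(v_u)$, and evaluation on $v_u$ is a nonzero functional on the fibre at $u$.
By Cramer's rule the determinant vanishes to order $T-R+1$ at each $u$.
So $m(T-R+1)\leq RD+c$, which is false for $T=\lfloor(RD+c)/m\rfloor+R$.
\renewcommand{\qedsymbol}{}
\end{proof}

We fix this value of $T$.
For large $D$ it satisfies $LT\leq CD$.

\begin{lemma}\label{height}
One can multiply the columns of $\mathcal{M}$ by nonzero integers of $\Q(\Xi)$ so that the entries become algebraic integers, all of whose conjugates are at most
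$$\exp\big(CD\log m+O_*(\log D)\big)$$
in absolute value.
\end{lemma}
\begin{proof}[Proof (of lemma)]
Consider an entry of $U(g_i(u),g_i(t)-g_i(u))$, and let $c_j$ be its coefficient of $(t-u)^j$, with $j<T$.
By Theorem \ref{denom} there is an integer $C_1\leq C$ such that the conjugates of $\Delta_g(u)^{C_1j}c_j$ are at most $m^{Cj}$, and such that this number becomes integral when multiplied by $\Lambda_T^{2w}$.

For $\eta$ in the basis, $\eta(v_u)$ is a fixed polynomial of degree at most $CL$ in these series, with coefficients pulled back from $A$.
The Taylor coefficients of a function pulled back from $A$ satisfy bounds of the same kind, up to a factor $O_*(T^{O_*(1)})$ and a fixed power of $\Delta_g(u)$.
The coefficients of $t^k$ at $u$ are at most $m^{CD}$.

So we multiply the column $(u,j)$ by $\Lambda_T^{CL}\Delta_g(u)^{C_1T+O_*(1)}$.
Since $\log\Lambda_T=O(T)$, the logarithm of a conjugate of an entry is then at most $C(D+T)\log m+CLT+O_*(\log D)$.
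\renewcommand{\qedsymbol}{}
\end{proof}

\begin{lemma}\label{rank}
For large $D$ and $p\geq2T$, the matrix $\mathcal{M}$ is integral at every prime above $p$, and its rank modulo that prime is at most
$$(1-\mu_p)mT+CT+CR\left(\frac{D}{L^2}+\frac pL\right)+O_*(1).$$
\end{lemma}
\begin{proof}[Proof (of lemma)]
The entries are integral because $p>T$.
We may assume $\mu_p>0$.
Take $\Psi$ as in Theorem \ref{elim} and divide it by the greatest common divisor of its coordinates.
That divisor has degree at most $Cp$, so it vanishes to order greater than $p/2$ at no more than $2C$ points.
At the other points counted by $\mu_p$ we still have $\Psi(v_{1,u},v_{2,u})\equiv0$ modulo $(t-u)^T$.

The new $\Psi$ is nonzero in every fibre over $\Delta_g\neq0$, and the fibres of $\cR^{(1)}\otimes\cR^{(2)}$ are domains.
Therefore multiplication by $\Psi$,
$$\cR^{(1)}_{L-k_1}\otimes\cR^{(2)}_{L-k_2}\longrightarrow\cR^{(1)}_L\otimes\cR^{(2)}_L,$$
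is injective on each of these fibres.
After we multiply by a fixed power of $\Delta_g$, its matrix consists of polynomials of degree at most $b=Cp+O_*(1)$.
It thus defines an injection of vector bundles on $\PP^1_{\Fp}$,
$$\mathcal{O}(-b)^{R_{L-k_1}R_{L-k_2}}\longrightarrow\mathcal{O}^{R_L^2},$$
whose cokernel has no torsion at the points of $\Xi$.

Let $\mathcal{Q}$ be this cokernel modulo its torsion.
It is generated by global sections and has degree at most $bR_L^2$.
Since $R_L$ is a polynomial in $L$, its rank is at most $CR_L^2/L$.
The curves $g_3$ and $g_4$ give a bundle $\mathcal{Q}'$ with the same properties.

We set aside the columns belonging to points not counted by $\mu_p$, and those belonging to the boundedly many points lost above.
There are at most $(1-\mu_p)mT+CT$ of these.
At each remaining $u$, the series $\eta(v_u)$ modulo $(p,(t-u)^T)$ depends only on the image of $\eta$ in the stalk of $\mathcal{Q}\otimes\mathcal{Q}'$ at $u$.
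So the remaining columns, as functionals on the rows, factor through $H^0(\PP^1,\mathcal{Q}\otimes\mathcal{Q}'(D-1))$.
This space has dimension
$$D\cdot\mathrm{rank}(\mathcal{Q}\otimes\mathcal{Q}')+\deg(\mathcal{Q}\otimes\mathcal{Q}')\ \leq\ CR\left(\frac D{L^2}+\frac bL\right).$$
\renewcommand{\qedsymbol}{}
\end{proof}

We can now combine the three lemmas.
Given a large $P$, take $D=\lceil P/\sqrt L\rceil$.
Scale the columns as in Lemma \ref{height}, and use Lemma \ref{zero} to choose a nonzero minor $\Omega$ with $RD$ rows.
It is an algebraic integer, and for large $D$ the logarithm of the absolute value of each conjugate is at most $CRD^2\log m$.

Let $2T\leq p\leq P$.
Then $p$ is unramified in $\Q(\Xi)$, and the valuation of $\Omega$ at a prime above $p$ is at least $RD$ minus the rank of $\mathcal{M}$ modulo that prime.
By Lemma \ref{rank} this is at least
$$RD\left(\mu_p-\frac C{\sqrt L}\right)$$
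once $D$ is large.
Taking the norm of $\Omega$ and using Chebyshev's bound, we find
$$\sum_{2T\leq p\leq P}\mu_p\log p\ \leq\ \frac{CP}{\sqrt L}+CD\log m\ \leq\ \frac{CP\log m}{\sqrt L}.$$
The primes below $2T$ contribute only $O(T)$ to such a sum, and $T\leq CP/\sqrt L$.
Since $\log p\geq\frac12\log P$ for all but $\sqrt P$ of the primes up to $P$, the theorem follows.
\end{proof}

\section{The Main Theorem}

By a cube of side $X$ we mean a product of $n$ sets of $X$ consecutive integers.
A point $\xi\in\Z^n$ with $\Delta(\xi)\neq0$ lies in $S(W)$ for all large $p$.
We regard $\xi$ as not special at $p$ whenever it does not lie in $S(W)$.

\begin{theorem}\label{main}
Let $Z$ be any closed subscheme of the bundle of lines in $V_0$, let $\kappa\geq1$, and put $\delta=1/(32d+9)$.
There is a constant $C$ such that for every cube $\cB$ of side $X$ contained in $[-X^\kappa,X^\kappa]^n$,
$$\limsup_{P\rightarrow\infty}\ \frac{\#\{(\xi,p):\ \xi\in\cB,\ p\leq P,\ \xi\ \text{is special at}\ p\}}{X^n\,\pi(P)}\ \leq\ CX^{-\delta}.$$
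\end{theorem}
\begin{proof}
A point which is special for $Z$ is special for one of the finitely many forms defining $Z$.
So we may assume that $Z$ is defined by one form.
We may also assume that $X$ is large.

Choose $\nu\in\Z^n$ at which the part of $\Delta$ of highest degree does not vanish.
We will use the lines $g_i(t)=c_i+t\nu$ with $c_i\in\Z^n$.

\begin{lemma}\label{indep}
There is a nonzero polynomial $J$ such that these four lines are independent whenever $J(c_1,\dots,c_4)\neq0$.
\end{lemma}
\begin{proof}[Proof (of lemma)]
Let $\Delta_0$ be the squarefree part of $\Delta$ over $\Q$.
The polynomials $\Delta_0(c_i+t\nu)$ have a constant leading coefficient in $t$.
Let $J$ be the product of their discriminants and their pairwise resultants.
The discriminants are not identically zero because $\Delta_0$ is squarefree.
The resultants are not identically zero because we can translate one $c_i$ by a multiple of $\nu$.

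Suppose $J\neq0$, and let $\Sigma_i$ be the set of roots of $\Delta_0(c_i+t\nu)$.
By the Zariski-van Kampen theorem, $\pi_1(\C\setminus\Sigma_i)$ maps onto $\pi_1(S(\C))$.
The group $\pi_1(\C\setminus\Sigma_i)$ is generated by loops which follow a path to a point of $\Sigma_i$, circle it closely and return.
The $\Sigma_i$ are disjoint, so these loops can be chosen to avoid the other $\Sigma_j$, and they are then trivial in $\pi_1(\C\setminus\Sigma_j)$.
Hence the monodromy group contains each factor of $\Gamma^4$.
\renewcommand{\qedsymbol}{}
\end{proof}

Let $\epsilon_p$ be the proportion of points of $\cB$ which are special at $p$.
Let $\cB'$ be a cube of side at most $CX$ containing $\cB-u\nu$ for $u=1,\dots,X$.
For $\mathbf{c}=(c_1,\dots,c_4)\in\cB'^4$, let $m_p(\mathbf{c})$ be the number of these $u$ for which all four points $c_i+u\nu$ are special.
For a fixed $u$ there are at least $\epsilon_pX^n$ suitable choices of each $c_i$.
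Therefore
$$\epsilon_p^4\ \leq\ X^{-4n}\sum_{\mathbf{c}\in\cB'^4}\frac{m_p(\mathbf{c})}X.$$

There are at most $CX^{4n-1}$ quadruples with $J(\mathbf{c})=0$, and they contribute at most $C/X$.
To each of the others we apply Theorem \ref{det}, with $\kappa+1$ in place of $\kappa$ and
$$\Xi=\{u\in\Z:\ 1\leq u\leq X,\ \Delta_g(u)\neq0\}.$$
This set has at least $X-4\deg\Delta$ elements.
The constant in that theorem does not depend on $\mathbf{c}$, and there are finitely many $\mathbf{c}$.
So we obtain
$$\limsup_{P\rightarrow\infty}\frac1{\pi(P)}\sum_{p\leq P}\epsilon_p^4\ \leq\ CX^{-1/(8d+2)}\log X.$$
H\"older's inequality now gives the Main Theorem.
\end{proof}

\begin{corollary}\label{wild}
For all but $O(X^{n-\delta/2})$ of the points $\xi$ in such a cube, the following hold.\\
1. The primes at which $\xi$ is ordinary and $\rho_\xi$ is tame have lower density at most $X^{-\delta/2}$.\\
2. If the family has full monodromy, there is a set of primes of upper density at least $1-X^{-\delta/2}$ at which $\xi$ is ordinary and $\rho_\xi$ is wildly ramified.
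When $w=1$ we may require in addition that $\mathrm{Pic}^0(\cX_\xi)$ have no point of order $p$ over the maximal unramified extension of $\Q_p$.
\end{corollary}
\begin{proof}
Only $O(X^{n-1})$ points have $\Delta(\xi)=0$.
Take $Z$ to be the trivial flag for part 1 and $Z_{\mathrm{bad}}$ for part 2.
By the Main Theorem, the lower density of special primes has average at most $CX^{-\delta}$ over the cube.
So it exceeds $X^{-\delta/2}$ for at most $CX^{n-\delta/2}$ points.
The two examples at the end of Section 3 translate this into the stated form.
\end{proof}

The curves $y^2=h(x)$, with $h$ monic of degree $2g+1$, have full monodromy for every $g\geq1$ \cite[Thm. 10.1.16]{KS}.
So do the smooth hypersurfaces of degree at least $3$ and any positive dimension, apart from cubic surfaces \cite{Be}.
Thus $100\%$ of the members of each of these families, ordered by their largest coefficient, have mod $p$ cohomology which is wildly ramified at $p$ for infinitely many $p$.
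For elliptic curves we obtain the result announced in the introduction.

\begin{corollary}
Among the elliptic curves $E:y^2=x^3+ax+b$ with $a,b\in\Z$, $|a|\leq X^2$ and $|b|\leq X^3$, all but a proportion $O(X^{-1/41})$ have the following property.
The good ordinary primes at which $\rho_{E,p}$ is wildly ramified, so that the newform of $E$ has no companion form, have upper density at least $1-X^{-1/41}$.
\end{corollary}
\begin{proof}
The family has full monodromy and $d=1$, so $\delta=1/41$.
Cover the box by $O(X)$ squares of side $X^2$ and apply Corollary \ref{wild} to each, with $\kappa=2$.
On inertia $\rho_{E,p}$ is the twist of $\rho_\xi$ by $\chi$, and a companion form would make it split \cite{Gr}.
\end{proof}

Finally, if we take for $\Xi$ a single Galois orbit, the average in Theorem \ref{det} becomes a statement about one variety.

\begin{theorem}
Suppose that $n=1$, that the family has full monodromy, and that it extends to a smooth projective family over an open set containing $0$ and every root of unity.
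Let $\eta>0$.
Then for every sufficiently large odd $N$, there is a set of primes $p$ of lower density at least $1-\eta$ such that the fibre at $\zeta_N$ is ordinary, with $\rho$ wildly ramified, at some prime of $\Q(\zeta_N)$ above $p$.
\end{theorem}
\begin{proof}
Let $\Sigma\subset\C$ be the finite complement of that open set, and fix $M\geq4$.
As $\Sigma$ contains neither $0$ nor a root of unity, the equation $s^k=s'$ with $s,s'\in\Sigma$ holds for only finitely many $k$.
So we can choose powers of two $k_1<\dots<k_M$ such that the preimages of $\Sigma$ under the curves $t\mapsto t^{k_i}$ are disjoint.
Every loop in $\C\setminus\Sigma$ based at $0$ lifts to a loop under such a map.
The argument of Lemma \ref{indep} then shows that any four of these curves are independent.

Let $\Xi$ be the set of primitive $N$th roots of unity, which each curve permutes.
For large $N$ it avoids the zeros of $\Delta$.
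Fix one of the forms defining $Z_{\mathrm{bad}}$, and let $\epsilon_p$ be the proportion of $\Xi$ which is special for it.
If $r(u)$ is the number of $i$ for which $u^{k_i}$ is special, then $r(u)\leq3+\binom{r(u)}4$.
Averaging over $u$ gives
$$M\epsilon_p\leq3+\sum\mu_p,$$
where the sum is over the choices of four curves.

By Theorem \ref{det}, the limit superior of the average of $\epsilon_p$ over $p\leq P$ is therefore at most $4/M$ when $N$ is large.
We add these bounds over the forms defining $Z_{\mathrm{bad}}$ and take $M$ large.
The primes for which every point of $\Xi$ is special for $Z_{\mathrm{bad}}$ then have upper density at most $\eta$.
\end{proof}

By \cite[Thm. 10.1.16]{KS} this applies, for every $g\geq1$, to the curves
$$y^2=(x-\zeta_N)(x-2)(x-3)\cdots(x-2g-1).$$

\begin{remark}
An exceptional set cannot be avoided in Corollary \ref{wild}, since a curve with complex multiplication is tame at all large $p$.
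We have not shown that these are the only exceptions, and the Question remains open for any particular curve over $\Q$.
Over $\Q$ we obtain upper rather than lower density, because the few bad members of a cube might change with $P$.
The method also needs a family with nonconstant period map, so it says nothing about an individual newform of weight greater than two.
\end{remark}

\end{document}
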